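\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{afir}[teo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[teo]{Remark}

\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\IFS}{IFS}
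\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{d}

\begin{document}

\title[Blending regions and strong foliations]{Blending regions above the entropy threshold and robustly minimal strong foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an iterated function system on a manifold of any dimension acquires a blending region after an arbitrarily $C^r$-small perturbation, $1\le r\le\infty$, as soon as it has a contracting ergodic measure whose entropy exceeds its rate of volume contraction. The number of maps is kept fixed, no conformality or bunching is assumed, and the threshold is sharp. We deduce that the strong foliations are minimal on an open and dense set near every robustly transitive one-step skew-product whose minimal sets carry such measures. We also obtain a dichotomy for an open and dense set of contracting systems in $\R^d$: the attractor either has dimension less than $d$ or robustly has interior. The same construction applies to hyperbolic sets of local diffeomorphisms, and proves the open and dense form of a conjecture of Berger on the existence of blenders.
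\end{abstract}

\maketitle

\section{Introduction}

A partially hyperbolic system has a strong stable and a strong unstable foliation. Their minimality, that is, the density of every leaf, is a basic source of transitivity. When the center is one-dimensional, much is known. Bonatti, D\'iaz and Ures~\cite{BDU} and Rodriguez Hertz, Rodriguez Hertz and Ures~\cite{RHU} showed that one of the two foliations is minimal for an open and dense set of robustly transitive systems. Crovisier and Potrie~\cite{CP} recently obtained both. For one-step skew-products with circle fibers, Barrientos and Cisneros~\cite{BC} proved the corresponding statement in every $C^r$ topology, building on Kleptsyn, Kudryashov and Okunev~\cite{KKO}. That proof passes through rotation numbers and is confined to dimension one.

For fibers of higher dimension, the main tool for robust minimality is the \emph{blending region}, the symbolic form of the blenders of Bonatti and D\'iaz~\cite{BD}; see~\cite{NP,HN,BC}. Blending regions are usually built by hand, from nearly affine maps with prescribed overlaps. To pass from examples to open and dense sets one must know which systems can be perturbed so as to have one.

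Two general results address this question for blenders. Moreira and Silva~\cite{MS} found blenders near horseshoes of large dimension whose weak stable direction is one-dimensional. Avila, Crovisier and Wilkinson~\cite{ACW} allow any dimension, but they use $C^1$ perturbations that make a horseshoe of almost maximal entropy affine. To our knowledge, no sharp criterion was available for nonlinear, nonconformal maps in the $C^r$ topology. We provide one for iterated function systems and for local diffeomorphisms.

\subsection{Minimality of strong foliations}
Let $M$ be a compact manifold of dimension $d\ge1$, possibly with boundary, and let $1\le r\le\infty$. Denote by $\IFS^r_k(M)$ the space of $k$-tuples $\F=(f_1,\dots,f_k)$ of $C^r$ embeddings $M\to\Int M$. If $M$ is closed and connected, these are diffeomorphisms. The associated \emph{one-step skew-product} is
\[
\Phi=\tau\ltimes\F:\Sigma_k\times M\to\Sigma_k\times M,\qquad \Phi(\omega,x)=(\tau\omega,f_{\omega_0}(x)),
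\]
where $\tau$ is the shift on $\Sigma_k=\{1,\dots,k\}^{\Z}$. When $\Phi$ is invertible, the \emph{strong unstable leaf} of a point $z$ is $\bigcup_{n\ge0}\Phi^n(W^{uu}_{loc}(\Phi^{-n}z))$, where
\[
W^{uu}_{loc}(\omega,x)=\{\omega':\omega'_i=\omega_i\text{ for all }i<0\}\times\{x\}.
\]
Strong stable leaves are defined symmetrically. We write $\mathcal F^{uu}(\Phi)$ and $\mathcal F^{ss}(\Phi)$ for the two foliations.

Orbits and invariant sets of $\F$ refer to the semigroup that it generates. A \emph{minimal set} is a nonempty closed invariant set containing no smaller one, and $\F$ is \emph{minimal} if $M$ is a minimal set. The system is \emph{transitive} if every nonempty open set has a dense orbit, and \emph{robustly transitive} if all nearby tuples are transitive. By~\cite{BC}, $\F$ is transitive if and only if $\Phi$ is.

Let $\nu$ be an ergodic $\Phi$-invariant probability. Let $\lambda_1\ge\dots\ge\lambda_d$ be its Lyapunov exponents along $M$, and let $h(\nu)$ be the entropy of its projection to $\Sigma_k$. We call $\nu$ a \emph{supercritical contracting measure} if
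\begin{equation}\label{eq:super}
\lambda_1<0\qquad\text{and}\qquad h(\nu)+\lambda_1+\dots+\lambda_d>0 .
\end{equation}
We say that $\F$ satisfies (S) if, for every minimal set $K$, there is such a measure on $\Sigma_k\times K$.

\begin{mainthm}\label{thm:A}
Let $M$ be closed and connected, and let $\F\in\IFS^r_k(M)$ be robustly transitive and satisfy \textup{(S)}. Then $\mathcal F^{uu}(\tau\ltimes\G)$ is minimal for every $\G$ in an open and dense subset of a neighborhood of $\F$. If $\F^{-1}=(f_1^{-1},\dots,f_k^{-1})$ also satisfies \textup{(S)}, the same holds for both strong foliations simultaneously.
\end{mainthm}

We call $\F$ \emph{mostly contracting} if, when the maps are chosen independently with equal probabilities, every ergodic stationary measure has $\lambda_1<0$.

\begin{maincor}\label{cor:1}
Let $M$ be closed and connected. Suppose that $\F\in\IFS_k^r(M)$ is robustly transitive and mostly contracting, and that $|\det Df_i|>1/k$ everywhere for all $i$. Then $\F$ is a $C^r$ limit of systems whose strong unstable foliation is robustly minimal.
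\end{maincor}

Theorem~\ref{thm:A} does not cover all robustly transitive systems. For $d\ge2$ we do not know whether (S) can be removed.

\subsection{Iterated function systems}
A nonempty open set $B$ is a \emph{blending region} for $\F$ if there are an open set $D\supset\overline B$ and elements $h_1,\dots,h_m$ of the semigroup, each a contraction of $\overline D$ into $D$, such that
\[
\overline B\subset h_1(B)\cup\dots\cup h_m(B).
\]
Theorem~\ref{thm:A} rests on the following result.

\begin{mainthm}\label{thm:B}
Suppose that $\F\in\IFS^r_k(M)$ has a supercritical contracting measure. Then every $\G$ in a $C^1$-open and $C^r$-dense subset of a neighborhood of $\F$ has a blending region.
\end{mainthm}

For uniformly contracting systems this leads to a complete generic description. Let $\mathbb B$ be the closed unit ball of $\R^d$, and let $\mathcal C^r_k\subset\IFS_k^r(\mathbb B)$ consist of the tuples with $\|Df_i\|<1$ for all $i$. Each $\F\in\mathcal C^r_k$ has a unique nonempty compact set $K_\F=\bigcup_if_i(K_\F)$, its \emph{attractor}. For a word $a=a_0\dots a_{n-1}$ write $f_a=f_{a_{n-1}}\circ\dots\circ f_{a_0}$, and put
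\[
P(\F)=\lim_{n\to\infty}\frac1n\log\sum_{|a|=n}\max_{\mathbb B}|\det Df_a| .
\]

\begin{mainthm}\label{thm:C}
For all $d\ge1$, $k\ge2$ and $1\le r\le\infty$, every $\F$ in an open and dense subset of $\mathcal C^r_k$ satisfies one of the following:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $P(\F)>0$, and some nonempty open set lies in $K_\G$ for all $\G$ that are $C^1$-close to $\F$;
\item $P(\F)<0$, and $K_\G$ has upper box dimension less than $d$ for all $\G$ that are $C^1$-close to $\F$.
\end{enumerate}
\end{mainthm}

In case (2) there is no blending region, so the threshold in~\eqref{eq:super} cannot be lowered. Theorem~\ref{thm:C} is an analogue, for attractors in any dimension, of the theorem of Moreira and Yoccoz~\cite{MY} on differences of Cantor sets in the line. For affine maps with typical translations, nonempty interior was obtained by Feng and Feng~\cite{FF} under additional assumptions. Our perturbations are nonlinear, so we say nothing about that finite-dimensional problem.

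\subsection{Blenders}
Let $f:M\to\Int M$ be a $C^r$ local diffeomorphism. A compact set $K=f(K)$ is \emph{hyperbolic} if it carries a continuous invariant bundle $E^s$, of dimension $d_s\geq1$, such that $Df$ uniformly contracts $E^s$ and uniformly expands $TM/E^s$. For a neighborhood $U$ of $K$ and $g$ close to $f$, let $W^u(g,U)$ be the set of points having an infinite backward $g$-orbit inside $U$. When $K$ is a basic set and $U$ is small, this is the local unstable set of the continuation of $K$. One speaks of a \emph{blender} when it robustly contains an open set.

Berger conjectured that blenders are typical when the entropy of $f|_K$ exceeds $d_s|\log\mu|$, where $\mu$ is the smallest contraction factor along $E^s$; see~\cite{Bie}. In that paper Biebler obtained unstable sets of positive measure for typical perturbations on surfaces. The entropy condition implies the hypothesis of the next theorem.

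\begin{mainthm}\label{thm:D}
Suppose that the topological pressure of $\log|\det Df|_{E^s}|$ on the hyperbolic set $K$ is positive, and let $U$ be a neighborhood of $K$. Then for every $g$ in a $C^1$-open and $C^r$-dense subset of a neighborhood of $f$, some nonempty open set is contained in $W^u(g',U)$ for all $g'$ that are $C^1$-close to $g$.
\end{mainthm}

The conjecture also asks that the exceptional set have infinite codimension. We prove only that it is nowhere dense.

\subsection{Organization of the paper}
All four theorems come from one covering statement, Theorem~\ref{teo:cover}. Its proof follows the two-step plan of Moreira and Yoccoz~\cite{MY}, also used in~\cite{MS}. A first perturbation gives a second moment estimate, as in the transversality method~\cite{PS}. A second, random perturbation turns a set of positive measure into a recurrent compact set.

The new point is the family of orbits to which these steps are applied. We use periodic orbits of length of order $n$ whose points are at mutual distance at least $n^{-O(1)}$. Such an orbit meets each local perturbation at most once. The estimates then involve only Jacobians, and the shapes of the images play no role. Localizing at these scales costs powers of $n$, while the hypothesis provides an exponential gain.

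Section~\ref{sec:blocks} introduces a common setting for iterated function systems and hyperbolic sets. Section~\ref{sec:isolated} produces the isolated periodic orbits, and Section~\ref{sec:cover} proves the covering theorem. Theorems~\ref{thm:B}, \ref{thm:C} and~\ref{thm:D} are proved in Section~\ref{sec:IFS}. Theorem~\ref{thm:A} and Corollary~\ref{cor:1} are proved in Section~\ref{sec:skew}.

\section{Block systems}\label{sec:blocks}

Let $\Loc^r_k(M)$ be the space of $k$-tuples of $C^r$ local diffeomorphisms $M\to\Int M$, with $k\geq1$. An \emph{orbit} of $\F\in\Loc^r_k(M)$ is a sequence of points $x_t$ together with letters $a_t$ such that $x_{t+1}=f_{a_t}(x_t)$.

\subsection{Blocks and their concatenations}
A \emph{box} is a cube $D=[-1,1]^{d_u}\times[-1,1]^{d_s}$ in a smooth chart of $\Int M$, where $d_u\ge0$ and $d_s\ge1$. We write its points as $(\xi,\zeta)$ and use the maximum norm. The next definition is the usual implicit representation of a hyperbolic branch; compare~\cite{PY}.

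\begin{defi}
A \emph{block} of length $N$ is a word $a$ of length $N$ together with a $C^1$ map $(X_a,Y_a):D\to\Int D$, of Lipschitz constant less than $1/4$, such that
\[
f_a(X_a(\xi,\zeta),\zeta)=(\xi,Y_a(\xi,\zeta))\qquad\text{for all }(\xi,\zeta)\in D,
\]
and such that $f_a$ is injective on the \emph{vertical strip} $V_a=\{(X_a(\xi,\zeta),\zeta)\}$. We put $H_a=f_a(V_a)$ and $J_a=|\det\partial_\zeta Y_a|$.

A \emph{block system} is a finite set $\W$ of blocks, with the same box and the same length, in which distinct blocks with the same word have disjoint vertical strips. It is \emph{supercritical} if $2^{-d_s}\,\#\W\cdot\min_{a\in\W}\min_DJ_a>1$.
\end{defi}

If $d_u=0$, a block is just a word that embeds $D$ in its interior as a strong contraction. By the implicit function theorem, a supercritical block system persists under $C^1$-small perturbations. Given one, we write $\kappa=\#\W\ge2$ and fix $0<J<1$ such that
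\[
\kappa J>1\qquad\text{and}\qquad J\le2^{-d_s}\min_{a\in\W}\min_D J_a
\]
for $\F$ and all nearby tuples.

Let $w=w_1\dots w_n\in\W^n$ and $(\xi,\zeta)\in D$. The equations
\[
\xi_{j-1}=X_{w_j}(\xi_j,\zeta_{j-1}),\qquad \zeta_j=Y_{w_j}(\xi_j,\zeta_{j-1}),\qquad \zeta_0=\zeta,\quad\xi_n=\xi
\]
form a fixed point problem for a $1/4$-contraction in the supremum norm. Their unique solution gives an orbit passing through $(\xi_j,\zeta_j)$ at time $jN$. We call it the \emph{orbit along $w$ with data $(\xi,\zeta)$}. Thus $w$ is again a block, with $X_w=\xi_0$ and $Y_w=\zeta_n$. In the same way, every bi-infinite sequence of blocks determines a unique orbit. The points of these orbits form a compact set $\mathcal O$.

The following properties hold uniformly for all tuples $C^1$-close to $\F$.

\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item\label{H1} At time $jN$, the orbits along $w$ with data $(\xi,\zeta)$ and $(\xi',\zeta')$ are at distance at most $4^{-j}|\zeta-\zeta'|+4^{-(n-j)}|\xi-\xi'|$. Orbits with the same data, for two tuples at $C^0$ distance $\delta$, stay within $C\delta$ of each other.
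\item\label{H2} If $w$ is $v$ followed by $j$ further blocks, then $J_w\ge J^jJ_v$ along each orbit. In particular $J_w\ge J^n$.
\item\label{H3} An orbit segment that has the same letters as an orbit in $\mathcal O$ and stays close enough to it is an orbit along the same blocks.
\end{enumerate}

For~\ref{H1}, suppose that $\xi=\xi'$. Descending induction gives $|\xi_j-\xi_j'|\le|\zeta_j-\zeta_j'|/4$, and then $|\zeta_j-\zeta'_j|\le|\zeta_{j-1}-\zeta_{j-1}'|/4$. The case $\zeta=\zeta'$ is symmetric. The last assertion is the stability of the fixed point of a contraction. For~\ref{H2}, use
\[
\partial_\zeta Y_{va}=\partial_\zeta Y_a\,(I-\partial_\xi Y_v\,\partial_\zeta X_a)^{-1}\partial_\zeta Y_v,
\qquad \|\partial_\xi Y_v\,\partial_\zeta X_a\|\le1/16 .
\]
Property~\ref{H3} holds because, at the times $jN$, the orbits in $\mathcal O$ lie in the interior of the vertical strips with a uniform margin.

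Every initial part of a block is a bi-Lipschitz embedding of its vertical strip. Hence~\ref{H1} extends to all intermediate times, up to a constant factor.

\subsection{Existence of supercritical block systems}
The next lemma is Katok's horseshoe construction~\cite{Ka}, in two situations where $C^1$ regularity suffices.

\begin{lem}\label{lem:katok}
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item If $\F\in\IFS^r_k(M)$ has a supercritical contracting measure on $\Sigma_k\times K$, with $K$ compact, then it has a supercritical block system with $d_u=0$ and $K\cap\Int D\ne\emptyset$.
\item Under the hypotheses of Theorem~\ref{thm:D}, $f$ has a supercritical block system whose orbits lie in a compact subset of $\Int U$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $h=h(\nu)$ and $\chi=\sum\lambda_i$, and fix $0<\varepsilon<(h+\chi)/4$. Write $f^N_\omega=f_{\omega_0\dots\omega_{N-1}}$. Choose $N_0$ with $\int\log\|Df^{N_0}_\omega(x)\|\,d\nu<0$. Birkhoff's theorem and the uniform continuity of the derivatives show that, for almost every $(\omega,x)$, the norm $\|Df^N_\omega\|$ decays exponentially on some ball around $x$.

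By the theorems of Birkhoff, Shannon--McMillan--Breiman and Egorov, there are $r_0,c>0$ and a set $\Gamma\subset\Sigma_k\times K$ of positive measure with the following property. For $(\omega,x)\in\Gamma$ and all $N$ beyond a fixed threshold,
\[
\|Df^N_\omega\|\le e^{-cN}\quad\text{and}\quad|\det Df^N_\omega|\ge e^{(\chi-\varepsilon)N}\quad\text{on }B(x,r_0),
\]
and the cylinder $[\omega_0\dots\omega_{N-1}]\times M$ has measure at most $e^{-(h-\varepsilon)N}$.

Shrink $\Gamma$ so that its projection to $M$ lies in the middle half of a box $D$ of diameter less than $r_0$. By the ergodic theorem, $\nu(\Gamma\cap\Phi^{-N}\Gamma)\ge\nu(\Gamma)^2/2$ for arbitrarily large $N$. For such $N$, the points of this intersection begin with at least $e^{(h-2\varepsilon)N}$ distinct words of length $N$. Each word is a block on $D$, and $J_a\ge e^{(\chi-2\varepsilon)N}$. These blocks form a supercritical system when $N$ is large.

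(2) The variational principle gives an ergodic measure $\nu$ on $K$, of entropy $h$, such that $h+\chi>0$, where now $\chi=\int\log|\det Df|_{E^s}|\,d\nu$. Fix $0<\varepsilon<(h+\chi)/4$. By Birkhoff's theorem and the Brin--Katok formula~\cite{BK}, for every small $\varepsilon_0$ there is a set $\Gamma$ of positive measure on which, for all large $N$, the $(N,\varepsilon_0)$-Bowen balls have measure at most $e^{-(h-\varepsilon)N}$ and $|\det Df^N|_{E^s}|\ge e^{(\chi-\varepsilon)N}$.

Take a chart centered at a point $x_*$ of the support of $\nu|_\Gamma$, with $E^s(x_*)$ as vertical axis. Forward images of horizontal directions stay at a definite angle from $E^s$. After a linear rescaling of $\xi$, their slopes near $x_*$ are therefore less than $1/8$. Backward images of vertical directions near $x_*$ have slopes less than $1/8$ as well, by continuity of $E^s$.

Let $D$ be a sufficiently small box centered at $x_*$. By the graph transform, each long orbit segment in $K$ that starts and ends near enough to $x_*$ determines a block, whose orbits follow the segment within $\varepsilon_0/4$. The injectivity condition holds because nearby backward orbits of one point coincide. If $\varepsilon_0$ is small, $J_a$ is at least $e^{-\varepsilon N}$ times the stable Jacobian of the segment.

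Restrict $\Gamma$ to a small ball around $x_*$ and choose $N$ as in (1). A maximal $(N,\varepsilon_0)$-separated subset of $\Gamma\cap f^{-N}\Gamma$ has at least $e^{(h-2\varepsilon)N}$ points. The corresponding blocks have disjoint vertical strips and form the required system.
\end{proof}

\section{Isolated periodic orbits}\label{sec:isolated}

\subsection{A generic condition}
\begin{lem}\label{lem:generic}
For a dense set of $\F\in\Loc^\infty_k(M)$, the following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item No periodic orbit leaves the same point by two different letters.
\item If $a$ is a nonempty word and $f_a(x)=x$, then $1$ is not an eigenvalue of $Df_a(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard $\F$ as one map $M\times\{1,\dots,k\}\to M$, and apply the multijet transversality theorem~\cite[Ch.~II, Thm.~4.13]{GG}. Suppose that a periodic orbit uses $e$ distinct pairs (point, letter) and $v\le e$ distinct points. In the space of $e$-fold jets, the coincidences among the sources have codimension $d(e-v)$, and prescribing the targets adds $de$. The space of sources has dimension $de$. So generically $e=v$, which is (1).

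When $e=v$, the orbit repeats a cycle of distinct points. The condition that the derivative along this cycle have a given root of unity as an eigenvalue is a proper algebraic condition on the $1$-jets. It raises the codimension above $de$, so it is generically avoided too. There are countably many conditions in all, and (2) follows.
\end{proof}

For the rest of this section $\F$ is as in Lemma~\ref{lem:generic}, and $\W$ is a block system with $\kappa\ge2$. By (2) and compactness, each $f_a$ has finitely many fixed points, and
\begin{equation}\label{eq:fix}
\dist(x,f_a(x))<\rho\quad\Longrightarrow\quad\dist(x,\operatorname{Fix}f_a)\le C_a\rho
\end{equation}
for all small $\rho$.

Each block $a$ has a unique fixed point $p_a\in V_a$, and $p_a\ne p_b$ for $a\ne b$. Indeed, if $p_a=p_b$ then the two vertical strips meet, so the words differ. Following $a$ and then $b$ would contradict (1).

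\subsection{Close returns are rare}
Choose blocks $(w_j)_{j\in\Z}$ independently and uniformly in $\W$. Let $(x_t)_{t\in\Z}$ be the corresponding orbit, where $w_j$ acts between the times $jN$ and $(j+1)N$.

\begin{lem}\label{lem:holder}
There are $C,\alpha>0$ such that at least one of the following holds for all balls $B(y,\rho)$ and all values of the conditioning blocks:
\begin{align}
\PP\big(x_0\in B(y,\rho)\mid w_j,\ j\ge0\big)&\le C\rho^\alpha,\label{eq:past}\\
\PP\big(x_0\in B(y,\rho)\mid w_j,\ j<0\big)&\le C\rho^\alpha.\label{eq:future}
\end{align}
\end{lem}

\begin{proof}
Let $H_\infty=\bigcap_wH_w$ and $V_\infty=\bigcap_wV_w$, where $w$ runs over all finite concatenations. Fix blocks $a\ne b$. The inverse branch of $a$ maps $H_\infty$ into itself. Hence $p_a\in H_\infty$ if $H_\infty\neq\emptyset$. Likewise $p_a\in V_\infty$ if $V_\infty\ne\emptyset$. If both sets were nonempty, then $p_a\in H_{b^j}\cap V_{b^j}$ for all $j$, which forces $p_a=p_b$. So one of them is empty.

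Suppose that $H_\infty=\emptyset$. By compactness there are $m_0$ and $\rho_0$ such that every ball of radius $\rho_0$ misses $H_v$ for some $v\in\W^{m_0}$. Let $q(\rho)$ be the supremum of the left side of~\eqref{eq:past}. Condition also on the $m_0$ blocks preceding time $0$. If $\rho\le\rho_0$, one choice of these blocks excludes $x_0\in B(y,\rho)$. For any other choice, this event confines $x_{-m_0N}$ to a ball of radius $L\rho$, with $L>1$ fixed. Thus
\[
q(\rho)\le(1-\kappa^{-m_0})\,q(L\rho)\qquad\text{for }\rho\le\rho_0,
\]
and~\eqref{eq:past} follows by iteration. This is the standard argument for self-similar measures~\cite{FL}. If $V_\infty=\emptyset$, the symmetric argument gives~\eqref{eq:future}.
\end{proof}

\begin{lem}\label{lem:return}
There is $C$ such that $\PP(\dist(x_t,x_{t'})<\rho)\le C\rho^\alpha$ for all $t<t'$ and $\rho>0$.
\end{lem}

\begin{proof}
Assume~\eqref{eq:past}. Let $jN\le t<(j+1)N$, and condition on $w_j,w_{j+1},\dots$. By~\ref{H1}, any two orbits $x,\tilde x$ with these blocks satisfy
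\[
\dist(x_{t'},\tilde x_{t'})\le C4^{-(t'-t)/N}\dist(x_t,\tilde x_t).
\]
Choose $t_0$ so that the factor on the right is at most $1/2$ when $t'-t\ge t_0$. In that case, two orbits that both return within $\rho$ satisfy $\dist(x_t,\tilde x_t)\le4\rho$. If $t'-t<t_0$, then~\eqref{eq:fix} places $x_t$ within $C\rho$ of a fixed finite set. In either case $x_{jN}$ is confined to a bounded number of balls of radius $C\rho$, and~\eqref{eq:past} applies.

If~\eqref{eq:future} holds instead, take $jN<t'\le(j+1)N$ and condition on $\dots,w_{j-1},w_j$. The same argument, with time reversed, confines $x_{(j+1)N}$.
\end{proof}

For $w\in\W^n$, put $\ell=nN$ and let $x_t(w)$, $t\in\Z/\ell\Z$, be the periodic orbit obtained by repeating $w$. We call $w$ \emph{$\rho$-isolated} if these $\ell$ points are at mutual distance at least $\rho$.

\begin{prop}\label{prop:isolated}
For large $n$, at least half of the elements of $\W^n$ are $n^{-3/\alpha}$-isolated.
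\end{prop}

\begin{proof}
Any two times lie in a cyclic interval of length at most $\ell/2$. Enlarge it by $\lceil n/8\rceil$ blocks on each side. The enlarged interval involves fewer than $n$ blocks, and these are independent when $w$ is uniformly distributed. By~\ref{H1}, the two points are within $C4^{-n/8}$ of the corresponding points of the random orbit considered above. By Lemma~\ref{lem:return}, they are closer than $n^{-3/\alpha}$ with probability $O(n^{-3})$. There are $O(n^2)$ pairs of times.
\end{proof}

\section{The covering property}\label{sec:cover}

\begin{teo}\label{teo:cover}
Let $\W$ be a supercritical block system for $\F\in\Loc^r_k(M)$. Arbitrarily $C^r$-close to $\F$ there is $\G=(g_1,\dots,g_k)$ admitting an integer $n$ and a nonempty open set $B$, with $\overline B\subset\Int D$, such that
\begin{equation}\label{eq:cover}
\overline B\subset\bigcup_{w\in\W^n}g_w(B\cap\Int V_w).
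\end{equation}
The same inclusion holds, with the same $B$, for all tuples $C^1$-close to $\G$.
\end{teo}

The last assertion follows from the compactness of $\overline B$. To prove the first, we may assume that $\F$ is smooth and satisfies Lemma~\ref{lem:generic}. All further perturbations are smooth, so we may also assume that $r$ is finite.

Throughout this section $n$ is large, and $C,c>0$ denote constants independent of $n$. Put
\[
\ell=nN,\qquad m=\lceil\sqrt n\,\rceil,\qquad\rho=n^{-3/\alpha},\qquad\sigma=\rho^2,\qquad\eta=\rho^{r+d+3}.
\]
Note that $4^{-m}$ is smaller than every fixed negative power of $n$.

\subsection{Choice of the words}
By Proposition~\ref{prop:isolated} and the pigeonhole principle, there is a set $\A\subset\W^n$ of $\rho$-isolated words with the following properties. They share their first $2m$ blocks, their points $x_0(w)$ are within $\sigma/100$ of each other, and
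\begin{equation}\label{eq:size}
\#\A\ge c\,\sigma^d\kappa^{n-2m}.
\end{equation}
The \emph{reference orbits} $x_t(w)$ are always those of the unperturbed tuple $\F$.

Fix $w_*\in\A$ and write $x_0(w_*)=(\xi_*,\zeta_*)$. Let $Z=Z^u\times Z^s$ be the cube of side $\sigma$ centered at this point. Put $\gamma(\zeta)=X_{w_*}(\xi_*,\zeta)$, computed for $\F$. The map $\gamma$ is $1/4$-Lipschitz, and $\gamma(\zeta_*)=\xi_*$.

When $d_u=0$, the coordinate $\xi$ and the map $\gamma$ are simply absent from what follows.

\subsection{The first perturbation}
Let $\rho'=\rho/C_0$, and take a maximal $\rho'$-separated subset of $\mathcal O$. Discard the points lying within $\rho/2$ of some $x_t(w_*)$ with $0\le t<mN$. We call the remaining points \emph{centers}.

For a center $p$ and $\theta\in[-\eta,\eta]^d$, let $\varphi_{p,\theta}$ be the time-one map of the constant vector field $\theta$ multiplied by a bump function of scale $\rho'$. We use a chart from a fixed finite atlas. We arrange that $\varphi_{p,\theta}$ is the translation by $\theta$ on $B(p,3\rho')$ and is supported in $B(p,C_1\rho')$. Here $C_1$ depends only on the atlas, and $C_0$ is chosen large compared with $C_1$ and the Lipschitz constants of the $f_i$.

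Choose independent uniform vectors $\theta_{i,p}\in[-\eta,\eta]^d$. Let $\Psi_i$ be the composition of the maps $\varphi_{p,\theta_{i,p}}$ in a fixed order, and set
\[
g_i=f_i\circ\Psi_i,\qquad\G=(g_1,\dots,g_k).
\]
There are $O(\rho^{-d})$ centers, and each vector field has $C^r$ norm $O(\eta\rho^{-r})$. So $\G$ is $O(\rho^3)$-close to $\F$ in the $C^r$ topology.

From now on, $Y_w$ and $J_w$ refer to $\G$. An orbit of $\G$ along some $w\in\A$ with data in $Z$ will be called \emph{admissible}.

\begin{afir}\label{cl:tube}
An admissible orbit along $w$ stays within $C\sigma$ of $x_t(w)$ for $0\le t\le\ell$. Its initial point $(\xi_0,\zeta)$ satisfies $|\xi_0-\gamma(\zeta)|\le2\cdot4^{-m}$.
\end{afir}

\begin{proof}
The first assertion is~\ref{H1}. Since $w$ and $w_*$ share $2m$ blocks, \ref{H1} also gives $\dist(x_t(w),x_t(w_*))\le C\sigma$ for $t\le mN$. Thus, during its first $m$ blocks, the admissible orbit avoids all the supports and is an orbit of $\F$. Compare it with the orbit of $\F$ starting at $(\gamma(\zeta),\zeta)$, using~\ref{H3} and~\ref{H1}.
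\end{proof}

For a measurable set $S\subset Z^s$ and $w\in\A$, define a function $T_wS$ on $Z^u\times\R^{d_s}$ by
\[
T_wS\,(\xi,Y_w(\xi,\zeta))=\frac{1}{J_w(\xi,\zeta)}\qquad\text{for }\xi\in Z^u,\ \zeta\in S,
\]
and by $0$ elsewhere. For each $\xi$, this is the density of the image of Lebesgue measure on $S$ under $Y_w(\xi,\cdot)$. In particular, $T_wS(y)>0$ exactly when some admissible orbit along $w$ ends at $y$ and starts with $\zeta\in S$. Put
\[
\LL S=\frac1{\#\A}\sum_{w\in\A}T_wS .
\]
We write $|S|$ for Lebesgue measure, and $\E$ for expectation over the vectors $\theta_{i,p}$.

\begin{afir}\label{cl:moment}
For every measurable $S\subset Z^s$ and every $y$,
\[
\E\big[(\LL S(y))^2\big]\le\big(C\eta^{-d}\sigma^{-d}|S|+e^{-cn}\big)\,\E\big[\LL S(y)\big].
\]
\end{afir}

\begin{proof}
By~\ref{H2}, $T_wS\le J^{-n}$. By~\eqref{eq:size} and $\kappa J>1$, the diagonal terms of $(\LL S)^2$ add up to at most $J^{-n}(\#\A)^{-1}\LL S\le e^{-cn}\LL S$.

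Fix $c_0>0$ such that each $g_i$ is injective on balls of radius $3c_0$, and such that distinct blocks with the same word have vertical strips more than $c_0$ apart. Let $w\ne w'$ belong to $\A$. Let $t_*<\ell$ be the last time at which either the letters of $w$ and $w'$ differ or $\dist(x_t(w),x_t(w'))>c_0$. Every block in which $w$ and $w'$ differ contains such a time. Hence $t_*\ge2mN$. Moreover, if $t_*$ lies in the $j$-th block from the end, then $w$ and $w'$ share their last $j-1$ blocks. We shall prove that
\begin{equation}\label{eq:pair}
\E\big[T_wS(y)\,T_{w'}S(y)\big]\le C\eta^{-d}J^{-j}|S|\;\E\big[T_{w'}S(y)\big].
\end{equation}

Suppose that two admissible orbits, along $w$ and along $w'$, both end at $y$. By local injectivity and descending induction, they agree at all times $t>t_*$. So the left side of~\eqref{eq:pair} vanishes unless
\begin{equation}\label{eq:meet}
\dist(x_{t_*+1}(w),x_{t_*+1}(w'))\le C\sigma ,
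\end{equation}
which we now assume.

Let $i$ be the letter of $w$ at time $t_*$. Choose a point $p$ of the separated set within $\rho'$ of $x_{t_*}(w)$. This point was not discarded, because $w$ is isolated and $x_t(w)$ is $C\sigma$-close to $x_t(w_*)$ for $t<mN$. Write $\theta=\theta_{i,p}$. We say that an orbit \emph{uses} $\theta$ at time $t$ if its letter at that time is $i$ and its point lies in $B(p,(C_1+1)\rho')$.

Since $w$ is isolated, admissible orbits along $w$ use $\theta$ only at time $t_*$. Admissible orbits along $w'$ never use it. At time $t_*$ this follows from the definition of $t_*$. If they used it at a time $t\ne t_*$, then $x_t(w')$ would be within $(C_1+3)\rho'$ of $x_{t_*}(w)$, and both would have the letter $i$. Applying $f_i$ and~\eqref{eq:meet} would give $\dist(x_{t+1}(w'),x_{t_*+1}(w'))<\rho$. This contradicts the isolation of $w'$.

Condition on all the vectors except $\theta$. Then $T_{w'}S(y)$ is determined. Suppose that it is positive, and let $z$ be the point at time $t_*+1$ of the corresponding orbit. If $T_wS(y)>0$, the orbit along $w$ that ends at $y$ also passes through $z$ at that time.

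Follow this orbit backward from $z$ to the beginning of the block containing $t_*$, using the local inverses along the reference orbit. Call the resulting point $\hat x(\theta)$. The vector $\theta$ enters once, as a translation, and at most $N$ steps are involved. So $\theta\mapsto\hat x(\theta)$ is injective, with Jacobian bounded below.

Let $v$ consist of the first $n-j$ blocks of $w$. Define $T^0_vS$ by the same formula as $T_wS$, but for all $\xi\in[-1,1]^{d_u}$ and for the tuple with $\theta=0$. Its integral is $2^{d_u}|S|$. The part of our orbit along $v$ does not use $\theta$, so~\ref{H2} gives
\[
T_wS(y)\le J^{-j}\,T^0_vS(\hat x(\theta)).
\]
Integrating in $\theta$, the conditional expectation of $T_wS(y)$ is at most $C\eta^{-d}J^{-j}|S|$. This proves~\eqref{eq:pair}.

For fixed $w'$ and $j$ there are at most $\kappa^{n-2m-j+1}$ words $w$. Since $\kappa J>1$,
\[
\frac1{\#\A}\sum_{j\ge1}\kappa^{n-2m-j+1}J^{-j}\le C\sigma^{-d}.
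\]
Summing~\eqref{eq:pair} over $w\ne w'$ proves the claim.
\end{proof}

\subsection{Points with many preimages}
Put $\Lambda=n\,\eta^{-d}\sigma^{-3d}$, which is a fixed power of $n$. Choose two further scales
\[
\delta\asymp n^{-2}\Lambda^{-31},\qquad\varepsilon\asymp\delta^{r+2},
\]
such that $\sigma/\delta$ and $\delta/\varepsilon$ are integers. Divide $Z^s$ into cubes $S$ of side $\delta$, called \emph{sites}, and divide these into cubes $Q$ of side $\varepsilon$. Let
\[
\Omega=\{(\xi,\zeta):\zeta\in Z^s,\ |\xi-\gamma(\zeta)|\le\varepsilon\}\subset Z,
\qquad\widehat Q=\{(\xi,\zeta)\in\Omega:\zeta\in3Q\},
\]
where $3Q$ is the concentric cube of triple side. The set $\Omega$ does not depend on the perturbation.

For $w\in\A$, let $\zeta^w$ be the fixed point of the contraction $\zeta\mapsto Y_w(\gamma(\zeta),\zeta_*)$. By~\ref{H1} it lies within $\sigma/10$ of $\zeta_*$.

For each $\zeta\in Z^s$, the map $\xi\mapsto\xi-\gamma(Y_w(\xi,\zeta))$ differs from the identity by a $1/16$-Lipschitz map. It vanishes at a point within $4^{-n}$ of $\gamma(\zeta^w)$. Hence the set of $\xi$ with $(\xi,Y_w(\xi,\zeta))\in\Omega$ lies between the cubes of radii $\varepsilon/2$ and $2\varepsilon$ around that point. On this set, $|Y_w(\xi,\zeta)-\zeta^w|\le\varepsilon$. Therefore, for every measurable $R\subset Z^s$,
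\begin{equation}\label{eq:mass}
\int_\Omega T_wR\le C\varepsilon^{d_u}|R|,\qquad\text{and}\qquad
\int_{\widehat Q}T_wR\ge\varepsilon^{d_u}|R|\quad\text{if }\zeta^w\in Q.
\end{equation}

Set
\[
u=\LL Z^s,\qquad q=\sum_{S}(\LL S)^2,
\]
where the sum runs over the sites. Claim~\ref{cl:moment} and~\eqref{eq:mass} give
\[
\E\int_\Omega u^2\le C\eta^{-d}\sigma^{-d}\varepsilon^{d_u},\qquad
\E\int_\Omega q\le C\eta^{-d}\sigma^{-d}\delta^{d_s}\varepsilon^{d_u}.
\]
Here we used that $e^{-cn}\le\delta^{d_s}$ for large $n$. By Markov's inequality, some choice of the vectors $\theta_{i,p}$ makes both integrals at most three times these bounds. We fix such a choice, and hence $\G$.

Let $\mu_Q|Q|$ be the proportion of $w\in\A$ with $\zeta^w\in Q$. We consider only cubes with $\mu_Q>0$. For these, $\widehat Q$ has volume comparable to $\varepsilon^d$. Write $\langle\,\cdot\,\rangle_Q$ for the average over $\widehat Q$. The sets $\widehat Q$ have bounded overlap, so for large $n$
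\begin{equation}\label{eq:sums}
\sum_Q\mu_Q|Q|=1,\qquad\sum_Q\langle u^2\rangle_Q|Q|\le\Lambda,\qquad\sum_Q\langle q\rangle_Q|Q|\le\Lambda\delta^{d_s}.
\end{equation}
Moreover, \eqref{eq:mass} gives
\begin{equation}\label{eq:lower}
\langle\LL R\rangle_Q\ge c\,\mu_Q|R|\qquad\text{for all measurable }R\subset Z^s.
\end{equation}

Split the sites into $3^{d_s}$ classes according to their grid coordinates modulo $3$. Choose a class carrying at least $4\beta$ of the first sum in~\eqref{eq:sums}, where $\beta=3^{-d_s}/4$. Call $Q$ \emph{good} if it lies in a site of this class and
\[
\mu_Q\ge\beta,\qquad\langle u^2\rangle_Q\le\Lambda\mu_Q/\beta,\qquad\langle q\rangle_Q\le\Lambda\delta^{d_s}\mu_Q/\beta .
\]
The cubes violating any one of these inequalities contribute at most $\beta$ to $\sum\mu_Q|Q|$. So the good cubes contribute at least $\beta$. Let $R\subset Z^s$ be their union.

\begin{afir}\label{cl:many}
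There is a measurable set $E\subset\Omega$ such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $|E\cap\widehat Q|\ge\Lambda^{-10}|\widehat Q|/8$ for every good cube $Q$;
\item for each $y\in E$ there are at least $\Lambda^{-20}\delta^{-d_s}/32$ sites $S$ with $\LL(R\cap S)(y)>0$.
\end{enumerate}
\end{afir}

\begin{proof}
Let $Q$ be good. By~\eqref{eq:lower} and the Cauchy--Schwarz inequality,
\[
(c\,\sigma^{d_s}\mu_Q)^2\le\langle u^2\rangle_Q\le\Lambda\mu_Q/\beta .
\]
Hence $\mu_Q\le\Lambda^2$ for large $n$. It follows that $|R|\ge\beta\Lambda^{-2}$. Using~\eqref{eq:lower} again, and $\LL R\le u$, we get
\[
\langle\LL R\rangle_Q\ge\Lambda^{-3},\qquad\langle(\LL R)^2\rangle_Q\le\Lambda^4,\qquad\langle q\rangle_Q\le\Lambda^4\delta^{d_s}.
\]
Define
\[
E=\{y\in\Omega:\ \LL R(y)\ge\Lambda^{-3}/2,\quad q(y)\le8\Lambda^{14}\delta^{d_s}\}.
\]
By the Paley--Zygmund inequality, the first condition holds on a proportion at least $\Lambda^{-10}/4$ of $\widehat Q$. By Markov's inequality, the second fails on a proportion at most $\Lambda^{-10}/8$. This proves (1).

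Finally, $\LL R=\sum_S\LL(R\cap S)$ and $\sum_S(\LL(R\cap S))^2\le q$. So at least $(\LL R(y))^2/q(y)$ terms of the first sum are positive at $y$. This proves (2).
\end{proof}

\subsection{The second perturbation}
For the sites $S$ containing a good cube, choose independent uniform vectors $\theta_S\in[-5\varepsilon,5\varepsilon]^d$. The sets $3Z^u\times3S$ have disjoint interiors, because these sites belong to one class. Using bump functions, define a diffeomorphism $\varphi$ supported in their union and such that
\[
\varphi^{-1}(x)=x+\theta_S\qquad\text{on }2Z^u\times2S .
\]
It is $O(\varepsilon\delta^{-r})$-close to the identity in the $C^r$ topology. Put $g_i'=g_i\circ\varphi$. Then $\G'=(g_1',\dots,g'_k)$ tends to $\F$ as $n\to\infty$.

Let $\Theta\ge2$ bound the Lipschitz constants of the local inverses of the $g_i$. Put $\vartheta=\Theta^{-\ell}\varepsilon/2$, and let $B$ be the open $\vartheta$-neighborhood of $E$. Choose a $(\Theta^{-\ell}\vartheta/2)$-dense subset $\mathcal N$ of $\overline B$ with at most $e^{Cn}$ points.

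Fix $y\in\mathcal N$, and choose $y_0\in E$ within $2\vartheta$ of $y$. For each site $S$ given by Claim~\ref{cl:many}(2), choose an admissible orbit that ends at $y_0$ and starts with $\zeta$ in a good cube $Q\subset S$. Pull $y$ back along this orbit by local inverses. We obtain an orbit of $\G$ that ends at $y$ and follows the chosen one within $\varepsilon$. Call its initial point $x_S$. None of these choices depends on the vectors $\theta_S$.

By Claim~\ref{cl:tube}, $x_S$ is within $2\varepsilon$ of $(\gamma(\zeta),\zeta)$. Thus $\widehat Q\subset x_S+[-5\varepsilon,5\varepsilon]^d$, and $\varphi^{-1}$ is the translation by $\theta_S$ on the $\varepsilon$-neighborhood of $x_S$. By Claim~\ref{cl:many}(1), the events $\{\varphi^{-1}(x_S)\in E\}$ each have probability at least $c\Lambda^{-10}$. They are independent for different sites. The probability that none of them occurs is therefore at most
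\[
\exp\big(-c\,\Lambda^{-30}\delta^{-d_s}\big)\le e^{-n^2}.
\]
Since $\#\mathcal N\le e^{Cn}$, we can fix $\varphi$ so that at least one of them occurs for every $y\in\mathcal N$.

\begin{proof}[Proof of Theorem~\ref{teo:cover}]
Let $y'\in\overline B$, and take $y\in\mathcal N$ within $\Theta^{-\ell}\vartheta/2$ of $y'$. Choose a site $S$ with $\varphi^{-1}(x_S)\in E$, and let $w$ be the corresponding word. Pulling $y'$ back along the same orbit gives a point $x'$ within $\vartheta/2$ of $x_S$, with $g_w(x')=y'$. Then $\varphi^{-1}(x')$ is within $\vartheta/2$ of $E$, so it belongs to $B$.

At the times $0<t<\ell$, the $\G$-orbit of $x'$ is within $C\sigma$ of $x_t(w)$. The support of $\varphi$ is within $C\sigma$ of $x_0(w)$. Since $w$ is $\rho$-isolated, the orbit avoids this support at all those times. Consequently
\[
g'_w(\varphi^{-1}(x'))=g_w(x')=y' .
\]
By~\ref{H3}, $\varphi^{-1}(x')$ lies in the interior of the vertical strip of $w$ for $\G'$. Thus~\eqref{eq:cover} holds for $\G'$. Finally, $B$ is nonempty by Claim~\ref{cl:many}(1), and $\overline B\subset2Z\subset\Int D$.
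\end{proof}

\section{Blending regions, attractors and blenders}\label{sec:IFS}

\begin{obs}\label{rem:blend}
Suppose that $d_u=0$ and that~\eqref{eq:cover} holds. Iterating it, we see that $\overline B$ is covered by the sets $g_w(B)$, $w\in\W^{jn}$, for every $j\geq1$. For large $j$ these maps are contractions of $D$ into $\Int D$ for the metric of $M$. So $B$ is a blending region. Also, the diameters of the sets $g_w(D)$ tend to zero. Hence \emph{the orbit closure of every point of $D$ contains $B$}.
\end{obs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Lemma~\ref{lem:katok}(1) gives a supercritical block system with $d_u=0$. It persists on a neighborhood of $\F$. Apply Theorem~\ref{teo:cover} at each point of this neighborhood, and use Remark~\ref{rem:blend}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\pi(\omega)=\lim_nf_{\omega_{-1}}\circ\dots\circ f_{\omega_{-n}}(0)$. Then $P(\F)$ is the pressure of the continuous potential $\omega\mapsto\log|\det Df_{\omega_0}(\pi(\omega))|$. In particular, it is continuous in the $C^1$ topology.

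Suppose that $P(\F)>0$. The variational principle gives an ergodic measure on $\Sigma_k$ whose lift to the graph of $\pi$ is a supercritical contracting measure. By Theorem~\ref{thm:B} and its proof, arbitrarily close to $\F$ there is a tuple with a blending region $B$ that persists under $C^1$ perturbations. The attractor contains $B$, by Remark~\ref{rem:blend}. So (1) holds on an open and dense subset of $\{P>0\}$.

Suppose that $P(\F)<0$. The attractor lies in $\Int\mathbb B$, and $K_\F=\bigcup_{|a|=n}f_a(K_\F)$. Hence, for some $\Theta>1$, the $c\Theta^{-n}$-neighborhood of $K_\F$ lies in $\bigcup_{|a|=n}f_a(\mathbb B)$. This union has volume at most $Ce^{nP(\F)/2}$. So the upper box dimension of $K_\F$ is less than $d$, and (2) holds on all of $\{P<0\}$.

It remains to show that $\{P\ne0\}$ is dense. We may assume that the $f_i$ are polynomial. Consider $\F_z=(zf_1,\dots,zf_k)$, which belongs to $\mathcal C_k^r$ for $0<z<1+\varepsilon$. For complex $z$ near a point of this interval, the maps $zf_i$ contract a complex neighborhood of $\mathbb B$ into itself. So the coding map and the potential extend holomorphically in $z$, with values in a fixed space of H\"older functions. The pressure is real-analytic on that space~\cite{Ru}. Therefore $z\mapsto P(\F_z)$ is real-analytic. Since $P(\F_z)\le\log k+d\log z$, it is not identically zero. Its zeros are thus isolated, and $P(\F_z)\ne0$ for all $z\ne1$ close to $1$.
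\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Lemma~\ref{lem:katok}(2) gives a supercritical block system that persists, with its orbits inside $U$, on a neighborhood of $f$. By Theorem~\ref{teo:cover} with $k=1$, the inclusion~\eqref{eq:cover} holds on a $C^1$-open and $C^r$-dense subset of that neighborhood. Applying it repeatedly gives every point of $B$ an infinite backward orbit along blocks. Hence $B\subset W^u(g',U)$ for every $g'$ satisfying~\eqref{eq:cover}.
\end{proof}

\section{Symbolic skew-products}\label{sec:skew}

In this section $M$ is closed and connected. For a nonempty compact set $A$, write $G(A)=\bigcup_ig_i(A)$. The space $M$ is a \emph{strict attractor} of $\G$ if $G^n(A)\to M$ in the Hausdorff metric for every such $A$. We use three facts from~\cite{BC}, of which the first is due to Sarizadeh.
\begin{enumerate}[label=(\roman*)]
\item If $\G$ is minimal and one of its maps has an attracting fixed point, then $M$ is a strict attractor of $\G$.
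\item If $M$ is a strict attractor of $\G$, then $\mathcal F^{uu}(\tau\ltimes\G)$ is minimal.
\item If $M$ is a strict attractor of $\G^{-1}$, then $\mathcal F^{ss}(\tau\ltimes\G)$ is minimal.
\end{enumerate}

\begin{lem}\label{lem:strict}
If $\G$ is minimal and some $g_a$ has an attracting fixed point, then $M$ is a strict attractor of $\G$.
\end{lem}

\begin{proof}
Let $N=|a|$, and let $\G^N$ be the system formed by all words of length $N$. Let $K_0$ be a minimal set of $\G^N$, so that $G^N(K_0)=K_0$. Put $K_j=G^j(K_0)$ for $0\le j<N$.

Each $K_j$ is minimal for $\G^N$. Indeed, let $K'\subset K_j$ be nonempty, closed and $\G^N$-invariant. Then $G^{N-j}(K')$ is a closed invariant subset of $K_0$, so it equals $K_0$. Hence $K'\supset G^N(K')=K_j$.

Thus the sets $K_j$ are pairwise equal or disjoint. Their union is closed and $\G$-invariant, so it is $M$. By connectedness $K_0=M$. By (i), $M$ is a strict attractor of $\G^N$. Since $G^{nN+j}(A)=G^{nN}(G^j(A))$, it is also a strict attractor of $\G$.
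\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The orbit closure of any point contains a minimal set. By (S) and Lemma~\ref{lem:katok}(1), the orbit therefore enters the interior of the box of some supercritical block system with $d_u=0$. By compactness, finitely many such systems, with boxes $D_1,\dots,D_p$, and finitely many words suffice for all points. So $\F$ has a neighborhood $\mathcal U$ of transitive tuples in which these block systems persist and every orbit enters some $D_j$.

Apply Theorem~\ref{teo:cover} to each of the $p$ systems. We get an open and dense set $\mathcal R\subset\mathcal U$ on which each $D_j$ contains an open set $B_j$ satisfying~\eqref{eq:cover}.

Let $\G\in\mathcal R$ and $x\in M$. By Remark~\ref{rem:blend}, the orbit closure of $x$ contains some $B_j$. It then contains the orbit of $B_j$, which is dense by transitivity. So $\G$ is minimal. Every block has an attracting fixed point, and Lemma~\ref{lem:strict} and (ii) show that $\mathcal F^{uu}(\tau\ltimes\G)$ is minimal.

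A system is transitive if and only if its inverse is, and inversion is a homeomorphism of $\IFS^r_k(M)$. If $\F^{-1}$ satisfies (S), the same argument and (iii) give an open and dense set near $\F$ on which $\mathcal F^{ss}$ is minimal. Intersect it with $\mathcal R$.
\end{proof}

\begin{obs}
Transitivity was used only at the end. Near any $\F$ satisfying (S), there is an open and dense set of systems for which every orbit closure has nonempty interior. These systems have at most $p$ minimal sets, since each minimal set contains some $B_j$.
\end{obs}

\begin{proof}[Proof of Corollary~\ref{cor:1}]
Every minimal set $K$ carries an ergodic stationary measure for the uniform weights. Its product with the one-sided Bernoulli measure has a natural extension $\nu$ on $\Sigma_k\times K$, which is ergodic and $\Phi$-invariant. We have $\lambda_1<0$ and $h(\nu)=\log k$. Moreover,
\[
\lambda_1+\dots+\lambda_d=\int\log|\det Df_{\omega_0}(x)|\,d\nu>-\log k .
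\]
So $\F$ satisfies (S), and Theorem~\ref{thm:A} applies.
\end{proof}

\end{document}
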